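\documentclass[11pt]{article}

\usepackage[utf8]{inputenc}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\1}{\mathbf 1}
\newcommand{\ee}{\mathbf e}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\Ent}{\mathsf H}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\ov}{ov}
\DeclareMathOperator{\dist}{dist}

\numberwithin{equation}{section}
\allowdisplaybreaks

\title{The Hypergraph Moore Bound for Nonlinear Codes}
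\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\vspace{-3em}

\begin{abstract}
The hypergraph Moore bound limits the minimum distance of a code defined by
sparse parity checks. We prove that the same bound holds for
\emph{arbitrary} checks. Suppose that $m$ bits are subject to $n$
constraints, that every bit occurs in at most $k$ of them, and that every
constraint reads $O(m/n)$ bits. If $m>C\,n^{k/2}/\ell^{k/2-1}$, then any
$2^{m-O(n)}$ solutions include one that lies within distance
$16\,\ell\log(en/\ell)$ of another solution. Feige's conjecture is the case
of parity constraints. It follows that nonlinear low-density codes beat
random linear ones in minimum distance by at most a logarithmic factor. The
proof lifts the Kikuchi graph to a graph of partially erased solutions, and
uses entropy to show that the lift keeps a constant fraction of the degree.
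\end{abstract}

\section{Introduction}

A graph of large average degree has a short cycle~\cite{AHL}.
Feige~\cite{Feige} conjectured the following extension: among
$C_k\,n^{k/2}/\ell^{k/2-1}$ vectors of weight $k$ in $\F_2^n$, some
$O_k(\ell\log n)$ sum to zero. Equivalently, a low-density parity-check
code~\cite{Gallager} of this length, with $n$ checks and $k$ checks per bit,
has minimum distance $O_k(\ell\log n)$. Naor and Verstra\"ete~\cite{NV} had
treated bounded $\ell$ and even $k$. Guruswami, Kothari, and
Manohar~\cite{GKM} proved the conjecture up to polylogarithmic factors,
which were reduced in~\cite{HKM,HKMMS}. It was settled independently by
Bandeira, Kunisky, Nizi\'c-Nikolac, Pesenti, and Wang~\cite{BKNPW} and by
Schmidhuber and Hastings~\cite{SH}, who obtained the distance
$O(\ell\log(en/\ell))$.

All of these results concern linear equations, as do the rate--distance
bounds for low-density codes in~\cite{BHL,IS,SY}. They leave open whether
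the obstruction comes from sparsity or from linearity. To make the question
precise, define a \emph{check system} on the variables $[m]$ to be a family
of checks $v$, each with a \emph{scope} $V_v\subseteq[m]$ and an arbitrary
set of allowed patterns in $\{0,1\}^{V_v}$. Its \emph{code}
$\cC\subseteq\{0,1\}^m$ consists of the words allowed by every check. For
$S\subseteq\cC$ put
\[
        d(S):=\min\{\dist(x,y):x\in S,\ y\in\cC,\ y\ne x\},
\]
so that $d(\cC)$ is the minimum distance. For a large nonlinear code one can
split the checks into random groups and apply the pigeonhole principle
within a group, as in lower bounds for read-$k$ branching
programs~\cite{BRS}. This gives distance about $n(n/m)^{1/(k-1)}$. For $k=3$
and $m=n^{3/2}$ that is $n^{3/4}$, while the Moore bound for parity checks is
$O(\log n)$. We show that the Moore bound holds in general.

\begin{theorem}[Nonlinear Moore bound]\label{thm:main}
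For every $k\ge2$ and $\beta\ge1$ there is a constant $C$ with the following
property. Consider a check system with $m$ variables and at most $n$ checks,
in which every variable lies in at most $k$ scopes and every scope has size
at most $\beta m/n$. For every set $S$ of at least $2^{m-\beta n}$ codewords
and every integer $1\le\ell\le n$, at least one of
\[
        d(S)\le16\,\ell\log\frac{en}{\ell},
        \qquad
        m\le C\,\frac{n^{k/2}}{\ell^{k/2-1}}
\]
holds.
\end{theorem}

Feige's conjecture is a special case, because the parity checks can be split
into at most $2n$ parity checks of size at most $\lceil km/n\rceil$. For
nonlinear checks the bound on the scopes is needed: a single check reading
all the variables can define any code. In terms of the check size, the
theorem reads as follows.

\begin{corollary}\label{cor:ldpc}
For every $k\ge3$ and $\beta\ge1$ there is a constant $C$ with the following
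property. Let a code of length $m$ be defined by checks on at most $w$
variables, where $C\le w\le m$, with every variable in at most $k$ checks.
Then fewer than $2^{(1-\beta/w)m}$ codewords are at distance more than
\[
        C\bigl(m\,w^{-k/(k-2)}+1\bigr)\log w
\]
from all other codewords. In particular, this bounds the minimum distance of
every such code of rate at least $1-\beta/w$.
\end{corollary}

Random parity checks give rate $1-O_k(1/w)$ and distance
$\Omega_k(m\,w^{-k/(k-2)})$, by the usual first-moment
calculation~\cite{Gallager,Feige}. So the corollary is sharp up to the factor
$\log w$.

We write $\log$ for the natural logarithm and measure entropy $\Ent$ in bits.
A \emph{constant} depends only on $k$ and $\beta$, and so does the notation
$O(\cdot)$ in the proofs. The constant $C$ is always chosen last.

\subsection{Overview of the proof}

\paragraph{The Kikuchi graph.}
Let $F_i$ be the set of checks that read the variable $i$. The Kikuchi
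graph~\cite{WEM,Hastings} of the hypergraph $\{F_i\}$ has as its vertices, or
\emph{rows}, sets $B$ of about $\ell$ checks. We use the version
of~\cite{GKM,HKM,SH} in which a move replaces $B$ by $B\sd F_i\sd F_j$, for
two variables $i,j$ that share a check. At the density in
Theorem~\ref{thm:main} its average degree is a large multiple of $\ell$. For
parity checks, $B$ is the set of violated checks, and a closed walk adds up
to a codeword. For general checks neither statement is true. Flipping a
second variable of a check need not repair it, and whether it does depends on
the rest of the scope.

\paragraph{Erasures in place of violations.}
We let a row record the checks that are \emph{erased}. Fix a set $U$ of
checks, called the window. A state consists of a row $B$ and a word $z$ that
agrees with a member of $S$ on the scopes of the checks in $U\setminus B$. We
flip only variables all of whose checks lie in $U$. A typical state can be
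completed on the erased scopes in a fraction $2^{-O(\ell)}$ of all possible
ways. Hence, among sufficiently many nearby states with the same row, two
have a common completion, and they yield two nearby codewords. The checks
outside $U$ remain satisfied because they read none of the flipped variables.

\paragraph{Moves survive the lift.}
The main step is to show that a constant fraction of the moves, weighted by
probability, lead from states to states. This is the purpose of the window.
Given all other bits of a codeword, each bit is usually determined. However,
$S$ lacks only $O(n)$ bits of entropy in total, so relative to a random
window one more scope lacks only $O(1)$ bits. Among a large constant number
of variables in one check, Fano's inequality then finds two that can be
flipped together with constant probability. The bits that a move erases and
the bits that it reveals are disjoint, and each of these two sets costs only
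another constant factor.

\paragraph{Growth.}
Under the assumption that $d(S)$ is large, a ball of states contains at most
$2^{O(\ell)}$ states over each row. The polynomial method shows that such a
ball has average degree $O(\ell)$. If the lifted graph has much larger
degree, its balls grow exponentially, and they run out of room at radius
$O(\ell\log(en/\ell))$.

\paragraph{Related work.}
The bundles of Section~\ref{sec:bundles} and the count of competing moves are
variants of those in~\cite{GKM,HKM,SH}. The dimension count and the
ball-growing argument in Lemma~\ref{lem:growth} are from~\cite{BKNPW}; we add
only the interpolation within a row. What is new is the lift by erasures and
its analysis in Section~\ref{sec:overlap}. Revealing a random set of
variables to control correlations is a familiar
device~\cite{Montanari,RT}. For arbitrary $w$-CNF formulas, Paturi, Pudl\'ak,
Saks, and Zane~\cite{PPSZ} bound the number of well-isolated solutions by
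about $2^{(1-\pi^2/(6w))m}$. Corollary~\ref{cor:ldpc} replaces $\pi^2/6$ by
any constant, at a larger isolation radius, when the clauses can be grouped
into checks of size $w$ with boundedly many checks per variable.

\paragraph{What is not proved.}
We do not treat general CNF formulas. We do not decide whether the factor
$\log(en/\ell)$ is necessary for $k\ge3$; to our knowledge this is open even
for parity checks. Finally, our constant $C$ grows rapidly with $k$, whereas
the constants of~\cite{SH} for parity checks are absolute.

\section{Bundles and moves}\label{sec:bundles}

By a \emph{system} we now mean a check system together with a set $S$ of its
codewords. We will often \emph{restrict} a system to a set $I$ of variables,
by fixing the other variables to their most frequent joint value in $S$. The
scopes become $V_v\cap I$, and neither the density $|S|/2^m$ nor $d(S)$
decreases.

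A system is \emph{$(k,n,\beta)$-partite} if its checks form $k$ parts of
exactly $n$ checks each, every variable lies in exactly one check of each
part, every scope has size at most $\beta m/n$, and $|S|\ge2^{m-\beta n}$. The
\emph{codegree} of two distinct checks $u,v$ is $|V_u\cap V_v|$. Put
$L:=n/\ell$. Until Section~\ref{sec:all} we work in the range
\begin{equation}\label{eq:range}
        1\le\ell\le n/2,
        \qquad
        m\ge C\,n\max\{1,L^{k/2-1}\}.
\end{equation}

\begin{theorem}\label{thm:core}
For every $k\ge1$ and $\beta\ge1$ there are $\varepsilon\in(0,1)$ and $C$ such
that every $(k,n,\beta)$-partite system satisfying \eqref{eq:range}, with all
codegrees at most $\varepsilon m/n$, has $d(S)\le8\,\ell\log(eL)$.
\end{theorem}

The proof ends in Section~\ref{sec:overlap}. We fix the constants
\begin{equation}\label{eq:constants}
 \gamma:=2^{k+1}\beta,\qquad
 K_0:=4\cdot16^k\gamma^2+1,\qquad
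 M:=\lceil2^{8K_0+4}\rceil,\qquad
 \Lambda:=16kM^2,
\end{equation}
together with $\varepsilon':=(8\cdot16^k\gamma k^2M^3)^{-1}$ and
$\varepsilon:=2^{-k-1}\varepsilon'$.

\subsection{Spread bundles and a dominant type}

\begin{definition}[Spread bundle]
For $0\le q\le k-1$ put
$h_q:=\lceil\Lambda^{q+1}\max\{1,L^{q-k/2}\}\rceil$. A \emph{spread bundle of
residual size $q$} is a set $\cB$ of $h_q$ variables, together with a
\emph{center} $Z$ of $k-q$ checks contained in $F_i$ for all $i\in\cB$. We
require that the \emph{residuals} $R_i:=F_i\setminus Z$ satisfy
\begin{equation}\label{eq:spread}
        \#\{i\in\cB:T\subseteq R_i\}<h_{q-|T|}
\end{equation}
for every set $T$ of checks with $1\le|T|\le q$.
\end{definition}

Take a maximal family of disjoint spread bundles, and call a variable free if
it lies in none of them. No check contains $h_{k-1}$ free variables.
Otherwise, choose a largest nonempty set $Z$ contained in $F_i$ for at least
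$h_{k-|Z|}$ free variables $i$. Any $h_{k-|Z|}$ of these would form a further
spread bundle. Summing over one part, there are fewer than $nh_{k-1}$ free
variables, and this is at most $m/2$ if $C\ge4\Lambda^k$.

The \emph{type} of a bundle is the set of parts met by its center. The
bundles of some type cover at least $2^{-k-1}m$ variables. Restrict the system
to these variables, and from now on write $m$ for their number. Every variable
lies in exactly one bundle, and all bundles have the same residual size $q$
and the same cardinality $h:=h_q$. There are $k-q\ge1$ \emph{center parts} and
$q$ \emph{residual parts}. Moreover,
\begin{equation}\label{eq:standing}
 |V_v|\le\frac{\gamma m}{n},\qquad
 |V_u\cap V_v|\le\frac{\varepsilon'm}{n},\qquad
 |S|\ge2^{m-\gamma n},\qquad
 mhL^{-q}\ge2^{-k-1}C\ell ,
\end{equation}
where the last bound follows from \eqref{eq:range} and $h\ge L^{q-k/2}$.

A \emph{random tuple} $(i_1,\dots,i_M)$ consists of $M$ distinct members of a
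uniformly random bundle, chosen uniformly and in random order. Each entry is
uniform on $[m]$, so it lies in a given check with probability at most
$\gamma/n$. If $q\ge1$, then $h_{q-1}\le2h/\Lambda$. So by \eqref{eq:spread}
two given entries have intersecting residuals with probability at most
$qh_{q-1}/(h-1)\le4k/\Lambda$. Hence, for every $q$,
\begin{equation}\label{eq:disjoint}
 \Pr[R_{i_1},\dots,R_{i_M}\text{ are pairwise disjoint}]\ge\frac78 .
\end{equation}

\subsection{Rows, moves, and contention}

A \emph{row} is a set of checks with exactly $\ell$ members in each residual
part and none in the center parts. There are $N:=\binom n\ell^q$ rows. Put
$a:=\lfloor q/2\rfloor$. Let $R_i^-$ be the portion of $R_i$ in the first $a$
residual parts, and let $R_i^+:=R_i\setminus R_i^-$.

A \emph{move} is a triple $\sigma=(i,j,P)$. Its \emph{labels} $i,j$ are
distinct members of one bundle with $R_i\cap R_j=\varnothing$. The set $P$
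consists of $\ell-1$ checks from each residual part and is disjoint from
$R_i\cup R_j$. The source and target of $\sigma$ are the rows
\[
 B_\sigma:=P\cup R_i^-\cup R_j^+,
 \qquad
 B'_\sigma:=P\cup R_j^-\cup R_i^+=B_\sigma\sd R_i\sd R_j .
\]
The \emph{reverse} move $(j,i,P)$ exchanges source and target.

By \eqref{eq:disjoint} there are at least $\frac78m(h-1)\ge mh/2$ ordered
pairs of labels. Each has $\binom{n-2}{\ell-1}^q\ge N(2L)^{-q}$ choices of $P$.
So \eqref{eq:standing} gives
\begin{equation}\label{eq:moves}
        \#\{\text{moves}\}\ge2^{-2k-1}C\ell N .
\end{equation}

We record two facts about a uniformly random move. First, its labels are
distributed as $(i_1,i_2)$ conditioned on having disjoint residuals, so
\begin{equation}\label{eq:marginal}
        \Pr[v\in R_i\cup R_j]\le3\gamma/n
        \qquad\text{for every check }v .
\end{equation}
Second, let $P^*$ consist of $\ell-1$ uniformly random checks from each
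residual part, independently of the labels. Since $\ell\le n/2$, it avoids
$R_i\cup R_j$ with probability at least $4^{-k}$. Therefore
\begin{equation}\label{eq:decouple}
        \E\,\varphi(i,j,P)\le4^k\,\E\,\varphi(i,j,P^*)
        \qquad\text{for every function }\varphi\ge0 .
\end{equation}

Call a variable $i'$ \emph{exposed} at a row $B$ if $|R_{i'}\cap B|\ge a$.
Both labels of a move are exposed at its source and at its target.

\begin{lemma}\label{lem:contention}
For a uniformly random move, the expected number of members of its bundle
that are exposed at its source is $O(1)$. The same holds for its target.
\end{lemma}

\begin{proof}
By reversal it suffices to treat the source. Fix the labels $i,j$. If $i'$ is
exposed, then for some $0\le t\le a$ its residual contains a $t$-subset $T$ of
$R_i\cup R_j$ and at least $a-t$ checks of $P$. There are at most $4^k$
choices of $T$, and each lies in at most $h_{q-t}$ residuals of the bundle. A
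given residual contains $a-t$ checks of $P^*$ with probability at most
$2^kL^{t-a}$. Finally,
\[
 h_{q-t}L^{t-a}\le2\Lambda^k\max\{L^{t-a},L^{q-a-k/2}\}\le2\Lambda^k,
\]
because $q\le k-1$ implies $q-a=\lceil q/2\rceil\le k/2$. Now apply
\eqref{eq:decouple}.
\end{proof}

\section{The lift by erasures}\label{sec:lift}

\subsection{Windows and states}

For a set $T$ of checks write $V(T):=\bigcup_{v\in T}V_v$. In this section we
fix a set $U$ of checks, the \emph{window}, and a number $\kappa\ge1$. A
variable $i$ is \emph{inner} if $F_i\subseteq U$. For a row $B$ put
\[
        Q_B:=V(U\setminus B).
\]
Every inner variable lies in $Q_B$, because rows avoid the center parts.

A \emph{state} is a pair $(B,z)$ of a row and a word $z\in\{0,1\}^m$. A
\emph{completion} of it is a pattern $\omega\in\{0,1\}^{V(U)\setminus Q_B}$
such that some member of $S$ agrees with $z$ on $Q_B$ and with $\omega$ on
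$V(U)\setminus Q_B$. The state is \emph{good} if at least a fraction
$2^{-\kappa}$ of all patterns $\omega$ are completions.

\begin{lemma}\label{lem:collision}
Suppose that more than $2^\kappa$ good states have the same row, that their
words agree on all variables that are not inner, and that these words are
pairwise within distance $r$. Then $d(S)\le r$.
\end{lemma}

\begin{proof}
Two of the states, say $(B,z)$ and $(B,z')$, have a common completion. Let
$x,x'\in S$ be the corresponding words, and put $y:=x+z+z'$ over $\F_2$. The
vector $z+z'$ is nonzero and is supported on inner variables, hence on $Q_B$.
So $y$ agrees with $x'$ on $V(U)$, and it satisfies every check in $U$. A check
outside $U$ reads no inner variable, so on its scope $y$ agrees with $x$. Thus
$y\in\cC$ and $0<\dist(x,y)\le r$.
\end{proof}

\subsection{Growth of balls}

A \emph{lifted edge} joins $(B_\sigma,z)$ to $(B'_\sigma,z+\ee_i+\ee_j)$, where
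$\sigma=(i,j,P)$ is a move with inner labels and $\ee_i$ is the $i$th unit
vector. Its \emph{color} is the bundle of $\sigma$. A nonempty graph is
\emph{admissible} if its vertices are good states, its edges are lifted edges,
and the edges of each color form a matching.

\begin{lemma}\label{lem:growth}
Put $\Delta:=q\ell+\kappa$. Let $g>1$, and let $s$ be an integer with
$g^s>2^\kappa N$. If some admissible graph has average degree at least
$4g\Delta$, then $d(S)\le4s$.
\end{lemma}

\begin{proof}
Suppose that $d(S)>4s$. Pass to a subgraph of minimum degree at least
$2g\Delta$, fix a vertex $(B^0,z^0)$, and let $\cN_t$ be the ball of radius $t$
around it. The words in $\cN_s$ are pairwise within distance $4s$ and differ
only on inner variables. By Lemma~\ref{lem:collision}, each row occurs at most
$2^\kappa$ times in $\cN_s$. In particular, $|\cN_s|\le2^\kappa N$.

Every state $(B,z)$ in the ball satisfies
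\[
        \1_B=\1_{B^0}+\sum_{i\in[m]}(z_i+z_i^0)\1_{R_i}
        \qquad\text{over }\F_2 .
\]
So $z$ determines the state, and $\1[v\in B]$ is an affine function of $z$. All
rows have size $q\ell$. Hence the indicator of having a given row $B^*$ is
$\prod_{v\in B^*}\1[v\in B]$, a polynomial in $z$ of degree at most $q\ell$.

On any set of $r$ words, every $\F_2$-valued function $f$ agrees with a
polynomial of degree at most $\log_2r$. Indeed, for $r\ge2$ split the set by a
nonconstant coordinate, and let $\chi$ be the affine indicator of the smaller
side. By induction, take $f_0$ interpolating $f$ on the other side and $f_1$
interpolating $f+f_0$ on the smaller side, and use $f_0+\chi f_1$. Applying
this within each row, we find that for $t\le s$ every function
$\cN_t\to\F_2$ is a polynomial of degree at most $\Delta$.

We can now use the dimension count of~\cite{BKNPW}. Choose a basis for the
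functions on $\cN_t$ consisting of $|\cN_t|$ monomials of degree at most
$\Delta$. Suppose that $\cN_t$ spans $e_\cB$ edges of color $\cB$. These form a
matching, so the functions that are constant on each of them form a subspace
of codimension $e_\cB$. This subspace contains every monomial with no variable
in $\cB$. Therefore at least $e_\cB$ basis monomials contain a variable of
$\cB$. The bundles are disjoint, so summing over $\cB$ shows that $\cN_t$ spans
at most $\Delta|\cN_t|$ edges.

Every edge at a vertex of $\cN_{t-1}$ lies within $\cN_t$. Thus
$2g\Delta|\cN_{t-1}|\le2\Delta|\cN_t|$ for $1\le t\le s$. This gives
$|\cN_s|\ge g^s>2^\kappa N$, a contradiction.
\end{proof}

\section{The degree of the lift}\label{sec:overlap}

It remains to find an admissible graph whose average degree is a large
multiple of $\ell$, with $\kappa=O(\ell)$.

\subsection{Deficiency and a random window}

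Let $x$ be uniform on $S$. For $Q\subseteq[m]$ define the \emph{deficiency}
$\df(Q):=|Q|-\Ent(x_Q)$. It is nondecreasing in $Q$ and takes values in
$[0,\gamma n]$. By the \emph{divergence} of a distribution on a cube we mean its
relative entropy, in bits, with respect to the uniform distribution. For
$Q\subseteq Q'$, the difference $\df(Q')-\df(Q)$ is the expected divergence of
the conditional law of $x_{Q'\setminus Q}$ given $x_Q$.

The first lemma is a form of Shearer's inequality~\cite{CGFS}.

\begin{lemma}\label{lem:shearer}
Let $Q\subseteq[m]$ be fixed, and let $A\subseteq[m]$ be a random set with
$\Pr[i\in A]\le\alpha$ for every $i\notin Q$. Then
$\E[\df(Q\cup A)-\df(Q)]\le\alpha\gamma n$.
\end{lemma}

\begin{proof}
For $i\notin Q$ put $\delta_i:=1-\Ent(x_i\mid x_{Q\cup[i-1]})\ge0$. By the chain
rule these numbers sum to $\df([m])-\df(Q)\le\gamma n$. Since conditioning
reduces entropy, the chain rule also gives
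$\df(Q\cup A)-\df(Q)\le\sum_{i\in A\setminus Q}\delta_i$.
\end{proof}

We choose the window at random, independently of tuples and moves. First draw
$\theta$ uniformly from $[\frac12,1]$. Then put checks into $U$ independently,
with probability $\theta/2$ in the center parts and $\theta/M$ in the residual
parts. The lower density in the residual parts will keep the entropy estimate
in Lemma~\ref{lem:flip} independent of $M$.

\begin{lemma}\label{lem:russo}
Let $\Phi$ be a nondecreasing function on sets of checks, with values in
$[0,\gamma n]$, and put $c_v:=\E[\Phi(U\cup\{v\})-\Phi(U\setminus\{v\})]$. Then
\[
 \sum_{v\text{ in center parts}}c_v\le4\gamma n,
 \qquad
 \sum_{v\text{ in residual parts}}c_v\le2M\gamma n .
\]
Moreover, every set $T$ of checks satisfies
$\E[\Phi(U\cup T)-\Phi(U\setminus T)]\le\lambda^{|T|}\sum_{v\in T}c_v$, where
$\lambda=4$ if $T$ lies in the center parts and $\lambda=2M$ in general.
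\end{lemma}

\begin{proof}
Let $c_v(\theta)$ be the expectation defining $c_v$, conditioned on $\theta$.
The Margulis--Russo formula says that the derivative of
$\E[\Phi(U)\mid\theta]$ is the sum of $c_v(\theta)/2$ over the center parts plus
the sum of $c_v(\theta)/M$ over the residual parts. Its integral over
$[\frac12,1]$ is at most $\gamma n$, which gives the first two bounds.

For the last bound, add the members of $T$ to $U\setminus T$ one at a time. The
increment at $v$ is the one defining $c_v$, with the membership of the other
checks of $T$ prescribed. Given $\theta$, each prescription holds with
probability at least $1/\lambda$.
\end{proof}

\subsection{Flipping two variables}

For $Q\subseteq[m]$, let $\mu_Q$ be the law of the word in $\{0,1\}^m$ that
equals $x$ on $Q$ and has independent uniform bits elsewhere. For $i,j\in Q$
define the \emph{overlap}
\[
        \ov(Q;i,j):=\sum_z\min\{\mu_Q(z),\mu_Q(z+\ee_i+\ee_j)\}.
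\]
It is one minus the total variation distance between $x_Q$ and
$x_Q+\ee_i+\ee_j$. Hence it can only increase when variables other than $i,j$
are removed from $Q$.

For labels $i,j$, let $A_{ij}$ be the set of variables that lie in at least two
checks of $R_i\cup R_j$, and put
\[
        Q_{ij}:=V\bigl(U\setminus(R_i\cup R_j)\bigr)\cup A_{ij}.
\]
Call the labels \emph{flippable} if both are inner and
$\ov(Q_{ij};i,j)\ge1/M$.

\begin{lemma}\label{lem:flip}
For a random window and a uniformly random move, the labels are flippable with
probability at least $c_1:=16^{-k}(2M)^{-2k}M^{-2}$.
\end{lemma}

\begin{proof}
Take a random tuple, and write $I:=\{i_1,\dots,i_M\}$. Let $Z$ be the center of
its bundle, let $R$ be the union of its residuals, and let $A$ be the set of
variables in at least two checks of $R$. By \eqref{eq:standing},
$|A|\le(kM)^2\varepsilon'm/n$. Put
\[
 \alpha:=\frac1{16^k\gamma n},
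 \qquad
 X:=\{i\in[m]:\Pr[i\in A]>\alpha\}.
\]
The set $X$ is deterministic, and $|X|\le\E|A|/\alpha\le m/(8M)$ by the choice
of $\varepsilon'$. So $I$ meets $X$ with probability at most $\frac18$.

\emph{The deficiency of the tuple.}
Put $W:=U\setminus(Z\cup R)$ and
\[
 Q_0:=V(W)\cup X,\qquad Q_1:=V(W\cup Z)\cup X,\qquad Q_2:=Q_1\cup A .
\]
Given the tuple and $\theta$, the events $U\cap R=\varnothing$ and
$Z\subseteq U$ are independent of $W$ and of each other. The first has
probability at least $(1-1/M)^{kM}\ge4^{-k}$, and the second has probability at
least $4^{-k}$.

On the first event, $W=U\setminus Z$. Apply Lemma~\ref{lem:russo} to
$\Phi(T):=\df(V(T)\cup X)$, and recall that $\Pr[v\in Z]\le\gamma/n$. We obtain
\[
 \E[\df(Q_1)-\df(Q_0)]
 \le4^k\,\E[\Phi(U\cup Z)-\Phi(U\setminus Z)]
 \le16^k\cdot\frac\gamma n\cdot4\gamma n .
\]
When both events occur, $W\cup Z=U$. Since $A$ is independent of $U$,
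Lemma~\ref{lem:shearer} gives
\[
 \E[\df(Q_2)-\df(Q_1)]
 \le16^k\,\E\bigl[\df(V(U)\cup X\cup A)-\df(V(U)\cup X)\bigr]
 \le16^k\alpha\gamma n=1 .
\]
So $\df(Q_2)-\df(Q_0)$ has mean at most $K_0$. By Markov's inequality and
\eqref{eq:disjoint}, with probability at least $\frac12$ the following three
statements all hold: the residuals of the tuple are pairwise disjoint,
$I\cap X=\varnothing$, and $\df(Q_2)-\df(Q_0)\le4K_0$.

\emph{A pair with large overlap.}
Fix such an outcome. Then $I\subseteq V(Z)\subseteq Q_2$. Also
$Q_0\subseteq Q_2\setminus I$, since all checks of the members of $I$ lie in
$Z\cup R$. Let $J$ be uniform on $I$ and independent of $x$, and put
$Y:=x_{Q_2}+\ee_J$. The mutual information between $J$ and $Y$ is
\[
 \Ent(Y)-\Ent(x_{Q_2})
 \le\Ent(x_{Q_2\setminus I})+M-\Ent(x_{Q_2})
 =\df(Q_2)-\df(Q_2\setminus I)\le4K_0 .
\]
Let $p_i$ be the law of $Y$ given $J=i$. The best guess of $J$ from $Y$ is
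wrong with probability
\[
 \frac1M\sum_y\Bigl(\sum_{i\in I}p_i(y)-\max_{i\in I}p_i(y)\Bigr)
 \le\frac1M\sum_{\{i,j\}\subseteq I}\sum_y\min\{p_i(y),p_j(y)\}
 =\frac1M\sum_{\{i,j\}\subseteq I}\ov(Q_2;i,j).
\]
If all these overlaps were below $1/M$, the error would be below $\frac12$.
Fano's inequality would then make the mutual information at least
$\frac12\log_2M-1>4K_0$, by \eqref{eq:constants}. So some pair in $I$ has
overlap at least $1/M$.

\emph{Placing the pair in the window.}
The entries of the tuple are exchangeable, and $Q_2$ does not depend on their
order. Hence, with probability at least $M^{-2}$, the residuals are pairwise
disjoint and $\ov(Q_2;i_1,i_2)\ge1/M$. This event depends only on the tuple and
on $W$. Given the tuple, $W$, and $\theta$, we have
\[
        U\cap(Z\cup R)=F_{i_1}\cup F_{i_2}
\]
with probability at least $16^{-k}(2M)^{-2k}$. In that case $i_1$ and $i_2$ are
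inner, and $Q_{i_1i_2}=V(W\cup Z)\cup A_{i_1i_2}\subseteq Q_2$. So they are
flippable. Conditioning on $R_{i_1}\cap R_{i_2}=\varnothing$ only increases the
probability of this outcome.
\end{proof}

\subsection{Usable moves}

Write $\Psi(T):=\df(V(T))$. For a move $\sigma=(i,j,P)$ put
$U_\sigma:=U\setminus(P\cup R_i\cup R_j)$ and
\[
        a_\sigma:=\Psi(U\setminus P)-\Psi(U_\sigma),
        \qquad
        b_\sigma:=\Psi(U)-\Psi(U_\sigma).
\]
Given a constant $K$, call $\sigma$ \emph{usable} if its labels are flippable,
$a_\sigma\le K$, $b_\sigma\le K\ell$, and at most $K$ members of its bundle are
exposed at each of $B_\sigma$ and $B'_\sigma$. The reverse of a usable move is
usable.

\begin{lemma}\label{lem:usable}
There are a constant $K\ge1$ and a window $U$ for which at least a fraction
$c_1/2$ of the moves are usable.
\end{lemma}

\begin{proof}
Choose the window and the move at random. We claim that $\E a_\sigma=O(1)$ and
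$\E b_\sigma=O(\ell)$. By \eqref{eq:decouple} we may replace $P$ by $P^*$.

For fixed $P^*$, apply Lemma~\ref{lem:russo} to $\Phi(T):=\Psi(T\setminus P^*)$
and the set $R_i\cup R_j$. With \eqref{eq:marginal}, this bounds the mean of
$a_\sigma$ by $(2M)^{2k}\cdot(3\gamma/n)\cdot2M\gamma n=O(1)$.

Next, $b_\sigma-a_\sigma=\Psi(U)-\Psi(U\setminus P^*)$. Draw the at most $k\ell$
members of $P^*$ one at a time. Given the set $P'$ already drawn, the next
member is uniform among at least $n/2$ checks of one residual part. By
Lemma~\ref{lem:russo} for $\Phi(T):=\Psi(T\setminus P')$, removing it lowers
$\Psi$ by at most $4M\gamma$ in expectation. This proves the claim.

By the claim, Lemma~\ref{lem:contention}, and Markov's inequality, for a large
constant $K$ the conditions involving $K$ fail with total probability at most
$c_1/2$. Now use Lemma~\ref{lem:flip} and average over $U$.
\end{proof}

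Fix this $K$ and this window, and put
\[
        c_2:=2^{-8KM-4}/M,\qquad K':=2K/c_2,\qquad\kappa:=K'\ell .
\]
Give the state $(B,z)$ the \emph{weight} $\mu_{Q_B}(z)$. The weights of all
states sum to $N$.

\begin{lemma}\label{lem:weight}
Every usable move $\sigma=(i,j,P)$ satisfies
\[
 \sum_z\min\bigl\{\mu_{Q_{B_\sigma}}(z),\
 \mu_{Q_{B'_\sigma}}(z+\ee_i+\ee_j)\bigr\}\ge c_2 ,
\]
where the sum is over those $z$ for which both $(B_\sigma,z)$ and
$(B'_\sigma,z+\ee_i+\ee_j)$ are good.
\end{lemma}

\begin{proof}
Write $Q:=Q_{B_\sigma}$, $Q':=Q_{B'_\sigma}$, and $Q^\cap:=Q\cap Q'$. The labels
are inner, so they lie in $Q^\cap$. We claim that $Q^\cap\subseteq Q_{ij}$.
Consider a variable of $Q^\cap$ outside $V(U\setminus(R_i\cup R_j))$. It lies in
a check of $(R_i\cup R_j)\setminus B_\sigma$ and in a check of
$(R_i\cup R_j)\setminus B'_\sigma$. These two sets are disjoint, so the variable
belongs to $A_{ij}$, as claimed. It follows that $\ov(Q^\cap;i,j)\ge1/M$.

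Let $\pi$ be the law of $x_{Q^\cap}$, and write $y':=y+\ee_i+\ee_j$ for
$y\in\{0,1\}^{Q^\cap}$. Let $f_y$ be the density, relative to the uniform
distribution, of $x_{Q\setminus Q^\cap}$ given $x_{Q^\cap}=y$. Define $f'_y$ in
the same way from $Q'$. Both $Q$ and $Q'$ lie between $V(U_\sigma)$ and
$V(U\setminus P)$. So the divergences of $f_y$ and of $f'_y$ each have
$\pi$-mean at most $a_\sigma\le K$. Let $\mathcal Y$ be the set of $y$ with
$\pi(y),\pi(y')>0$ for which $f_y$ and $f'_{y'}$ both have divergence at most
$4KM$. Markov's inequality gives
\[
        \sum_{y\in\mathcal Y}\min\{\pi(y),\pi(y')\}
        \ge\frac1M-\frac2{4M}=\frac1{2M}.
\]

The Bretagnolle--Huber inequality~\cite[Lemma~2.6]{Tsybakov} states that if a
density $f$ has divergence $t$ bits, then $\min\{f,1\}$ has uniform mean at
least $2^{-t-1}$. Also,
\[
 \min\{\pi(y)f_y,\ \pi(y')f'_{y'}\}
 \ge\min\{\pi(y),\pi(y')\}\,\min\{f_y,1\}\,\min\{f'_{y'},1\}.
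\]
The last two factors depend on disjoint sets of variables, namely
$Q\setminus Q^\cap$ and $Q'\setminus Q^\cap$, so their uniform means multiply.
Hence the sum in the lemma, taken over \emph{all} $z$, is at least
$\frac1{2M}\,2^{-8KM-2}=2c_2$.

It remains to discard the states that are not good. Suppose that $\mu_Q(z)>0$
and that $(B_\sigma,z)$ is not good. Then the law of $x_{V(U)\setminus Q}$ given
$x_Q=z_Q$ is supported on less than a fraction $2^{-\kappa}$ of its cube, so its
divergence exceeds $\kappa$. The mean of this divergence is
$\Psi(U)-\df(Q)\le b_\sigma\le K\ell$. Hence these $z$ have $\mu_Q$-measure at
most $K\ell/\kappa=c_2/2$. The same bound holds at $B'_\sigma$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:core}]
For $\tau>0$ let $G_\tau$ be the following multigraph. Its vertices are the good
states of weight greater than $\tau$. It has an arc for every pair $(\sigma,z)$
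such that $\sigma$ is usable and both ends of the corresponding lifted edge are
vertices. The arcs come in mutually reverse pairs, and each pair counts as one
edge.

The integral over $\tau$ of the number of vertices is at most $N$. By
\eqref{eq:moves} and Lemmas~\ref{lem:usable} and~\ref{lem:weight}, the integral
of the number of arcs is at least $c_3C\ell N$, where $c_3:=2^{-2k-2}c_1c_2$.
So some nonempty $G_\tau$ has average degree at least $c_3C\ell$.

An arc leaving a given state is determined by its ordered pair of labels, and
both labels are exposed at the row of that state. By usability, each color
therefore has maximum degree at most $K^2$. A maximal matching in each color
keeps at least a fraction $1/(2K^2)$ of its edges. We obtain an admissible graph
of average degree at least $c_3C\ell/(2K^2)$.

Put $g:=2^{K'+2k}$ and $s:=\lfloor\ell\log(eL)\rfloor+1$. Then
\[
 \log_2(2^\kappa N)\le K'\ell+k\ell\log_2(eL)
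 \le(K'+2k)\,\ell\log(eL)<s\log_2g .
\]
Also $\Delta=q\ell+\kappa\le(k+K')\ell$. None of $c_3,K,K',g$ depends on $C$, so
we may choose $C$ with $c_3C/(2K^2)\ge4g(k+K')$. Lemma~\ref{lem:growth} then
gives $d(S)\le4s\le8\,\ell\log(eL)$.
\end{proof}

\section{All sparse systems}\label{sec:all}

It remains to dispense with the codegree hypothesis and the partite structure.

\subsection{Large codegrees}

Checks that share many variables can be merged, which lowers $k$.

\begin{proposition}\label{prop:partite}
For every $k\ge1$ and $\beta\ge1$ there is $C$ such that every
$(k,n,\beta)$-partite system satisfying \eqref{eq:range} has
$d(S)\le8\,\ell\log(eL)$.
\end{proposition}

\begin{proof}
We use induction on $k$, for all $\beta$ at once. For $k=1$ all codegrees vanish
and Theorem~\ref{thm:core} applies. Let $k\ge2$, and take $\varepsilon$ from
Theorem~\ref{thm:core} for $k$ and $2\beta$. Call a pair of checks \emph{heavy}
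if its codegree exceeds $\varepsilon m/(2n)$.

Suppose first that $F_i$ contains no heavy pair for $m'\ge m/2$ variables $i$,
and restrict to these. The new system is $(k,n,2\beta)$-partite, and its
codegrees are at most $\varepsilon m'/n$. So Theorem~\ref{thm:core} applies when
$C$ is large.

Otherwise there are two parts such that, for at least $m/k^2$ variables $i$, the
two checks of $F_i$ in these parts form a heavy pair. The heavy pairs between
these parts form a bipartite graph. Its maximum degree is at most
$2\beta/\varepsilon$, since the scopes within a part are disjoint. By K\H{o}nig's
edge-coloring theorem it is a union of at most $2\beta/\varepsilon$ matchings.
One of these matchings contains the pairs of $m'\ge\varepsilon m/(2\beta k^2)$
variables. Restrict to those variables.

Now replace each matched pair of checks by their conjunction. The other checks
in the two parts have empty scope and are satisfied, so we discard them. Pad the
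merged part to size $n$ with checks that have empty scope and are always
satisfied. The code of the restricted system is unchanged, and the system is now
$(k-1,n,2\beta^2k^2/\varepsilon)$-partite. Since $L\ge1$, it satisfies
\eqref{eq:range} for $k-1$, with the constant required by the induction
hypothesis, provided that $C$ is large.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Suppose that $m>C\,n\,(n/\ell)^{k/2-1}$. If some variable lies in no check, then
$d(S)=1$. Otherwise, for some $1\le j\le k$, at least $m/k$ variables lie in
exactly $j$ checks. Assign the checks to $j$ parts uniformly at random. For some
assignment, $m'\ge m/k^{k+1}$ of these variables have one check in each part.
Restrict to them, and pad each part to exactly $2n$ checks.

The new system is $(j,2n,2k^{k+1}\beta)$-partite, and $\ell$ is at most half the
size of a part. Since $k\ge2$ and $j\le k$,
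\[
        \max\{1,(2n/\ell)^{j/2-1}\}\le2^k(n/\ell)^{k/2-1}.
\]
So Proposition~\ref{prop:partite} applies when $C$ is large. It gives
$d(S)\le8\,\ell\log(2en/\ell)\le16\,\ell\log(en/\ell)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:ldpc}]
As long as two checks have scopes of size at most $w/2$, replace them by their
conjunction. At most $n:=\lceil2km/w\rceil\le3km/w$ checks remain, and each
scope has size at most $w\le3km/n$. Let $S$ be any set of at least
$2^{(1-\beta/w)m}\ge2^{m-\beta n}$ codewords. Let $C_0\ge1$ be the constant of
Theorem~\ref{thm:main} for $k$ and $3k\beta$, and put
\[
        \ell:=\bigl\lfloor n\,(C_0n/m)^{2/(k-2)}\bigr\rfloor+1 .
\]
Then $m>C_0n^{k/2}/\ell^{k/2-1}$, and $\ell\le n$ once $w>3kC_0$. Moreover
$\ell=O(m\,w^{-k/(k-2)}+1)$ and $n/\ell\le w^2$. Theorem~\ref{thm:main} now gives
$d(S)=O\bigl((m\,w^{-k/(k-2)}+1)\log w\bigr)$, as required.
\end{proof}

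\end{document}
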